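\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\lct}{lct}
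\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\divi}{div}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{que}[prop]{Question}
\newtheorem{expl}[prop]{Example}

\title{Singularities of large local volume in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $n$-dimensional klt singularity with local volume at least $\frac23n^n$ is a hypersurface singularity. This classifies all such singularities: their local volumes are $n^n$ and $2(1-\frac1m)^mn^n$ for $6\le m\le n$. We also determine the third largest local volume, and the singularities attaining it, in every dimension $n\ge4$. As an application, a Sasaki--Einstein manifold with at least two thirds of the volume of the round sphere is the round sphere or a Stiefel manifold.
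\end{abstract}

\maketitle

\section{Introduction}

To an $n$-dimensional klt singularity $x\in X$, Chi Li \cite{Li18} attached its local volume $\hvol(x,X)$. We call
\[
\theta(x,X):=\hvol(x,X)/n^n
\]
the \emph{density} of the singularity. The volume of a K-semistable Fano variety bounds the density of each of its points from below \cite{Liu18}, so one wants to know which singularities have large density. The largest density is $1$, and it characterizes smooth points \cite{LX19}. The $m$-dimensional ordinary double point has density
\[
p_m:=2\left(1-\tfrac1m\right)^m .
\]
These numbers increase to $2/e\approx0.736$, and the first few are
\[
p_2=\tfrac12,\quad p_3=\tfrac{16}{27}\approx0.5926,\quad p_4\approx0.6328,\quad p_5\approx0.6554,\quad p_6\approx0.6698.
\]
The ODP Gap Conjecture of \cite{SS17} asserts that $p_n$ is the second largest density in dimension $n$. It was proved for $n\le3$ in \cite{LL19,LX19}, for local complete intersections in \cite{Liu22}, and recently in general in \cite{OAI26a,OAI26b}.

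For threefolds much more is known. Liu \cite{Liu25} classified the klt threefold singularities with local volume at least $9$, by bounding the local volumes of non-hypersurface singularities. His inequality between local volumes and minimal log discrepancies has been extended to all dimensions by Han \cite{Han26}. To our knowledge, no classification below the ordinary double point was known in any dimension $n\ge4$.

In this article we give such a classification in all dimensions, down to a density that does not depend on the dimension. It rests on the following bound.

\begin{thm}\label{thm:main}
Let $x\in X$ be an $n$-dimensional klt singularity that is not a hypersurface singularity. Then $\theta(x,X)<\frac23$. If $n\ge4$, then also $\theta(x,X)<p_{n-1}$.
\end{thm}

A \emph{double point of rank $r$} is a hypersurface singularity of multiplicity $2$ whose equation has quadratic part of rank $r$. It need not be isolated.

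\begin{thm}\label{thm:list}
Let $x\in X$ be an $n$-dimensional klt singularity.
\begin{enumerate}
\item We have $\theta(x,X)\ge\frac23$ if and only if $x\in X$ is smooth or a double point of rank $r\ge7$. In the latter case $\theta(x,X)=p_{r-1}$. Thus the densities in $[\frac23,1]$ are exactly $1$ and the numbers $p_m$ with $6\le m\le n$.
\item Suppose that $n\ge4$ and that $x\in X$ is neither smooth nor an ordinary double point. Then $\theta(x,X)\le p_{n-1}$, with equality if and only if $x\in X$ is an $A_k$-singularity with $2\le k\le\infty$.
\end{enumerate}
\end{thm}

In particular, for $n\ge6$ we obtain the $n-4$ largest local volumes, where two were known before. The proof does not use the results of \cite{OAI26a,OAI26b}, so it also gives a new proof of the ODP Gap Conjecture for $n\ge4$. We do not expect the constant $\frac23$ to be optimal. It cannot be replaced by any number smaller than $4/e^2\approx0.541$; see Example \ref{expl:sharp} and Question \ref{que:sharp}.

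Theorem \ref{thm:list} has the following consequences for Einstein metrics and for K-stability.

\begin{thm}\label{thm:SE}
Let $L$ be a compact connected Sasaki--Einstein manifold of dimension $2n-1\ge3$. If $\vol(L)\ge\frac23\vol(\mathbb S^{2n-1})$, then $L$ is the round sphere or the Stiefel manifold $V_2(\bR^{n+1})$ with its homogeneous Sasaki--Einstein metric.
\end{thm}

\begin{thm}\label{thm:Fano}
Let $V$ be an $n$-dimensional K-semistable $\bQ$-Fano variety with $(-K_V)^n\ge\frac23(n+1)^n$. Then every singular point of $V$ is a double point of rank at least $7$. In particular, $V$ is a local complete intersection that is smooth in codimension $5$.
\end{thm}

Here is an outline of the proof of Theorem \ref{thm:main}. We let a smooth point tend to $x$ along a curve and take flat limits of the powers of its maximal ideal. If $\hvol(x,X)>(n-\frac12)^n$, the limits form a finitely generated filtration. Its graded ring defines a reduced Gorenstein cone $S$, which is a degeneration of both $X$ and $\bA^n$. The degeneration from $\bA^n$ controls the points of $S$ with nontrivial $\bG_m$-stabilizer. If $X$ is not a hypersurface, then either some stabilizer has order at least $3$, or the fixed locus of $\mu_2$ has a component of dimension $c\ge2$. Moreover, $c$ is odd if the total space of the degeneration from $X$ has hypersurface singularities along that component. Each point with nontrivial stabilizer gives a valuation on $X$ with small normalized volume, and this already yields the bound $p_{n-1}$. When $c\ge2$ these valuations move in a family. Differentiating along the family gains a factor independent of $n$, which yields the bound $\frac23$.

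Several ideas come from earlier work. The closest is \cite{OAI26b}, which reduces to isolated K-polystable cones and uses adjoint vanishing to construct a Gorenstein degeneration and a singular slice with nontrivial stabilizer. Lemma \ref{lem:point}, and its use together with a supremum over all singularities, are modeled on that paper. Limits of ideals at nearby smooth points appear in \cite{AS95}. Deducing finite generation from a saturation property is an idea of Shokurov \cite{Sho03}, and differentiation in a parameter comes from \cite{EKL95}.

\section{Preliminaries}

We work over $\bC$ and use the terminology of \cite{KM98}. A \emph{singularity} $x\in X$ is a closed point on a normal variety, with no boundary divisor. It is a \emph{hypersurface singularity} if its embedding dimension is at most $\dim X+1$. An $A_k$-singularity has equation $x_1^2+\dots+x_n^2+x_{n+1}^{k+1}$, where the last term is omitted if $k=\infty$.

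\subsection{Local volumes}

Let $x\in X$ be an $n$-dimensional klt singularity. We write $\Val_{X,x}$ for the set of real valuations centered at $x$ with finite log discrepancy $A_X$. For $v\in\Val_{X,x}$ put $\fa_j(v):=\{f\in\cO_{X,x}\mid v(f)\ge j\}$ and $\vol(v):=\lim_j n!\,\ell(\cO_{X,x}/\fa_j(v))/j^n$. Then
\[
\hvol(x,X):=\inf_{v\in\Val_{X,x}}A_X(v)^n\vol(v).
\]
It suffices to take the infimum over divisorial valuations, by which we mean positive multiples of $\ord_F$ for prime divisors $F$ over $X$. The local volume depends only on the completed local ring, and it does not change under extensions of algebraically closed base fields; see \cite[Sections 2.1 and 4]{Liu25} for references.

\begin{thm}\label{thm:known}
Let $x\in X$ be an $n$-dimensional klt singularity.
\begin{enumerate}
\item \textup{\cite{LL19,LX19}} We have $\theta(x,X)\le1$. Smooth points have density $1$, ordinary double points have density $p_n$, and singular surface points have density at most $\frac12$.
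\item \textup{\cite[Theorem 1.2]{Liu25}} If $n=3$ and $x\in X$ is not a hypersurface singularity, then $\theta(x,X)\le\frac12$.
\item \textup{\cite[Theorem 1.3]{XZ21}} If $(y\in Y)\to(x\in X)$ is a quasi-\'etale Galois cover of germs of degree $h$, then $\theta(y,Y)=h\,\theta(x,X)$.
\item \textup{\cite[Theorem 27]{Liu18}} We have $\hvol(x,X)\le\lct(\fc_\bullet)^n\mult(\fc_\bullet)$ for every graded sequence $\fc_\bullet$ of $\fm_x$-primary ideals.
\item \textup{\cite[Theorem 1.7]{LZ21}} If $D\ni x$ is a klt Cartier divisor, then $\theta(x,X)\ge\theta(x,D)$.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite{Blu18}, \cite[Theorems 1.1 and 3.10]{XZ21}}]\label{thm:minimizer}
There is a unique $\xi\in\Val_{X,x}$ with $A_X(\xi)=n$ and $\vol(\xi)=\theta(x,X)$. It is K-semistable, in the following sense. For $w\in\Val_{X,x}$, let $\sigma_j(w)$ be the average of the jumping numbers of the filtration induced by $w$ on $\cO_{X,x}/\fa_j(\xi)$. Then
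\[
\lim_{j\to\infty}\frac{\sigma_j(w)}{j}\le\frac{A_X(w)}{n+1}.
\]
\end{thm}

We also use two facts from \cite{JM12,BdFFU15}. First, $A_X$ is lower semicontinuous for the topology of pointwise convergence, and the sets $\{v\mid v(\fm_x)\ge1,\ A_X(v)\le C\}$ are compact. Second, if $v'$ is the monomial retraction of $v$ to a log resolution, then $A_X(v')\le A_X(v)$, with equality only if $v'=v$.

\subsection{Convex bodies}\label{sec:convex}

Let $\nu$ be a valuation of $\bC(X)$ with value group $\bZ^n$, given by taking leading exponents of power series expansions. Assume that $\bZ^n$ is ordered first by a linear form $w$, and that $w\circ\nu\in\Val_{X,x}$. We denote this real valuation by $w$ as well. Let $\Gamma:=\nu(\cO_{X,x}\setminus0)$, and let $\Sigma\subset\bR^n$ be the closed convex cone generated by $\Gamma$. For a graded sequence $\fc_\bullet$ of $\fm_x$-primary ideals, let $\Delta(\fc_\bullet)$ be the closure of $\bigcup_j\frac1j\nu(\fc_j\setminus0)$.

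By \cite{Cut13,KK14}, the set $\Delta(\fc_\bullet)$ is convex, $\Sigma\setminus\Delta(\fc_\bullet)$ is bounded, and
\begin{equation}\label{eq:covol}
\mult(\fc_\bullet)=n!\vol\bigl(\Sigma\setminus\Delta(\fc_\bullet)\bigr).
\end{equation}
More precisely, $\Gamma\setminus\nu(\fc_j\setminus0)$ has $\ell(\cO_{X,x}/\fc_j)$ elements, and after scaling by $1/j$ these sets equidistribute in $\Sigma\setminus\Delta(\fc_\bullet)$. Their values under $w$ are the jumping numbers of $w$ on $\cO_{X,x}/\fc_j$.

If $G\ge0$ is homogeneous of degree one on $\Sigma$, then $\int_\Sigma e^{-G}=n!\vol\{G<1\}$ and $\int_\Sigma we^{-G}=(n+1)!\int_{\{G<1\}}w$. In particular, $\vol(w)=\int_\Sigma e^{-w}$. Now let $\xi$ be the minimizer, and put $G(\gamma):=\sup\{\lambda\mid\gamma\in\lambda\Delta(\fa_\bullet(\xi))\}$. Then Theorem \ref{thm:minimizer} gives
\begin{equation}\label{eq:moments}
\int_\Sigma e^{-G}=\theta,\qquad\int_\Sigma Ge^{-G}=n\theta,\qquad\int_\Sigma we^{-G}\le A_X(w)\,\theta,
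\end{equation}
where $\theta=\theta(x,X)$.

\section{Degenerations from nearby smooth points}\label{sec:degen}

In this section, $x\in X=\Spec R$ is a klt singularity of dimension $n\ge2$ with
\begin{equation}\label{eq:large}
\hvol(x,X)>\left(n-\tfrac12\right)^n.
\end{equation}
Then $\theta(x,X)>\frac12$, so $K_X$ is Cartier at $x$ by Theorem \ref{thm:known}(1),(3). After shrinking, $X$ is klt and its canonical sheaf has a generator $\omega$.

Choose a smooth affine pointed curve $0\in T$ and a morphism $T\to X$ sending $0$ to $x$ and $T\setminus\{0\}$ into the smooth locus. Let $\cI_j\subset\cO_{X\times T}$ be the $j$-th symbolic power of the ideal of its graph. Define
\[
\fb_j:=\cI_j\cdot\cO_{X\times\{0\}}\subset R,\qquad B:=\bigoplus_{j\ge0}\fb_j/\fb_{j+1},
\]
with $\fb_j=R$ for $j\le0$. Then $\fb_1=\fm_x$ and $\fb_i\fb_j\subset\fb_{i+j}$. Each $\cO_{X\times T}/\cI_j$ is finite and torsion free over $T$, hence flat. Therefore
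\[
\cY:=\Spec_T\bigoplus_{j\ge0}\cI_j/\cI_{j+1}\longrightarrow T
\]
is flat and has a fiberwise $\bG_m$-action. Its fiber over $0$ is $S:=\Spec B$. Its other fibers are $\bA^n$ with the scaling action. In particular, $B$ has the Hilbert function of a polynomial ring in $n$ variables, and $\mult(\fb_\bullet)=1$. By Theorem \ref{thm:known}(4),
\begin{equation}\label{eq:lct}
\lct(\fb_\bullet)>n-\tfrac12 .
\end{equation}

At the generic point of the graph, the multiplier ideal $\cJ(X\times T,\cI_a^{(j+n)/a})$ agrees with $\cI_{j+1}$. Hence it is contained in $\cI_{j+1}$. The restriction theorem \cite[Theorem 9.5.13]{Laz04} gives
\begin{equation}\label{eq:saturation}
\cJ\bigl(X,\fb_a^{(j+n)/a}\bigr)\subset\fb_{j+1}\qquad\text{for all }a\ge1,\ j\ge0.
\end{equation}

\begin{lem}\label{lem:divisors}
The ring $B$ is reduced. There are finitely many $\bZ$-valued divisorial valuations $v_i\in\Val_{X,x}$ with $A_X(v_i)=n$ such that, for every $j$,
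\[
\fb_j=\{f\in R\mid v_i(f)\ge j\text{ for all }i\}.
\]
\end{lem}

\begin{proof}
For $0\ne f\in R$ put $\zeta(f):=\sup\{j\mid f\in\fb_j\}$. Consider the compact set
\[
K:=\{v\in\Val_{X,x}\mid v\ge\zeta\text{ on }R,\ A_X(v)\le n\}.
\]
Suppose that $\zeta(f)<\infty$. By \eqref{eq:saturation}, for every $a$ there is a divisorial valuation $v$ with $v(\fb_a)\ge a$ and
\begin{equation}\label{eq:test}
A_X(v)+v(f)\le n+\zeta(f).
\end{equation}
The sets of valuations satisfying these two conditions are compact, and they decrease when $a$ is replaced by a multiple. So some $v\ge\zeta$ satisfies \eqref{eq:test}, and this $v$ lies in $K$. Taking $f=1$ shows that $K\ne\emptyset$, so $\zeta$ is finite on $R\setminus0$. By \eqref{eq:lct} we have $A_X>n-\frac12$ on $K$. Hence $\phi(f):=\min_{v\in K}v(f)$ satisfies
\[
\zeta(f)\le\phi(f)<\zeta(f)+\tfrac12.
\]
Since $\phi(f^k)=k\phi(f)$, every positive multiple of $\phi(f)$ has fractional part less than $\frac12$. Thus $\phi(f)\in\bZ$ and $\phi=\zeta$. In particular $\zeta(f^k)=k\zeta(f)$, so $B$ is reduced.

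Write $\bar f\in B$ for the initial form of $f$. Let $\fp$ be a minimal prime of $B$, and put $M:=\{f\mid\bar f\notin\fp\}$. The nonempty closed sets $K_f:=\{v\in K\mid v(f)=\zeta(f)\}$ satisfy $K_{ff'}=K_f\cap K_{f'}$ for $f,f'\in M$. By compactness, some $v_\fp\in K$ agrees with $\zeta$ on $M$.

We claim that $v_\fp$ is $\bZ$-valued. Suppose that $\bar g\in\fp$. As $B$ is reduced and $\fp$ is minimal, there is $f\in M$ with $\bar f\bar g=0$. Replacing $g$ by $fg$ lowers the nonnegative number $v_\fp(g)-\zeta(g)$ by a positive integer. After finitely many steps we reach an element of $M$, where this number is $0$. This proves the claim.

Fix $a$ such that $(X,\fb_a^{(n-1/2)/a})$ is klt, and let $v'$ be the retraction of $v_\fp$ to a log resolution of $(X,\fb_a)$. It has integer weights and $K_X$ is Cartier, so $A_X(v')\in\bZ$. Since $v'(\fb_a)=v_\fp(\fb_a)\ge a$, we have
\[
n-\tfrac12<A_X(v')\le A_X(v_\fp)\le n.
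\]
Hence $v_\fp=v'$ is divisorial and $A_X(v_\fp)=n$. Its log discrepancy for the klt pair $(X,\fb_a^{(n-1/2)/a})$ is at most $\frac12$. By \cite[Proposition 2.36]{KM98}, there are only finitely many such valuations. Finally, every $\bar f$ lies outside some minimal prime, so $\zeta=\min_\fp v_\fp$.
\end{proof}

Let $\cR:=\bigoplus_{j\in\bZ}\fb_jt^{-j}$, graded by $j$, so that $\deg t=-1$. Put $\cX:=\Spec\cR$. Then $\{t=0\}=S$ and $\{t\ne0\}=X\times\bG_m$.

\begin{prop}\label{prop:total}
The algebra $\cR$ is finitely generated, and $\cX$ is Gorenstein and klt. Its canonical sheaf is generated by the form $\Omega:=t^{-n}\omega\wedge dt$, which has degree $n-1$.
\end{prop}

\begin{proof}
The divisors underlying the $v_i$ have log discrepancy at most $\frac12$ for a klt pair on $X$. By \cite[Corollary 1.4.3]{BCHM10}, there is a $\bQ$-factorial projective birational model extracting exactly these divisors, and it is of Fano type over $X$. So $\cR$ is finitely generated by \cite[Corollary 1.3.2]{BCHM10}.

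Let $w_i(\sum_jf_jt^j):=\min_j(v_i(f_j)+j)$. Then $\cR$ is the subring of $R[t^{\pm1}]$ on which all $w_i$ are nonnegative. Thus $\cX$ is normal, and each component of $S$ has valuation $w_i$ for some $i$. The log discrepancy of $w_i$ over $X\times\bA^1$ is $n+1$, so $\omega\wedge dt$ vanishes to order $n$ along that component. Therefore $\Omega$ has no zeros or poles.

Let $w$ be a $\bG_m$-invariant divisorial valuation centered in $S$, and let $v$ be its restriction to $\bC(X)$. Then $v(\fb_j)\ge jw(t)$ for all $j$. By \eqref{eq:lct},
\[
A_\cX(w)=A_X(v)-(n-1)w(t)>0.
\]
An equivariant resolution now shows that $\cX$ is klt. In particular it is Cohen--Macaulay, and hence Gorenstein.
\end{proof}

It follows that $B$ is finitely generated and Cohen--Macaulay. By Nakayama's lemma, $\cY$ is of finite type over $T$. Let $o\in S$ be the vertex. Every point of $S\setminus\{o\}$ has a finite stabilizer in $\bG_m$.

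\begin{prop}\label{prop:fixed}
Let $P\in S\setminus\{o\}$ have stabilizer $\mu_h$ with $h\ge2$.
\begin{enumerate}
\item The variety $\cX$ is singular at $P$.
\item Suppose that $P\in\cX$ is a hypersurface singularity. Then the fixed locus of $\mu_h$ is smooth at $P$, with tangent space $(T_P\cX)^{\mu_h}$. If $h=2$, its dimension at $P$ is odd.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $P\in\cX$ is a hypersurface singularity, possibly smooth. Choose a minimal equivariant formal embedding of this germ. We may take the coordinates $x_i$, and the equation $F$ if there is one, to be eigenvectors of $\mu_h$. Let $c$ be the number of invariant coordinates.

The germ $P\in S$ is the complete intersection defined by $t$ and $F$, or by $t$ alone. Its flat equivariant deformation $\cY$ is defined, in the variables $x_i$ and an invariant parameter on $T$, by eigenvectors lifting these equations. We obtain the fixed locus of $\mu_h$ on $\cY$ by setting the non-invariant variables to zero. The non-invariant equations then vanish identically. As $t$ is not invariant, this fixed locus is cut out in a smooth germ of dimension $c+1$ by at most one equation. There is no equation unless $F$ exists and is invariant.

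On the other hand, $\mu_h$ acts freely on $\bA^n\setminus\{0\}$. So near $P$ the fixed locus on $\cY$ lies in $S$, and thus in the $c$-dimensional invariant subspace. It follows that $F$ exists and is invariant, and that the fixed locus on $S$ is the whole invariant subspace. The fixed loci on $S$ and on $\cX$ coincide, since $t$ vanishes at fixed points. This proves (1) and the first part of (2).

Let $h=2$. The canonical module at $P$ is generated by the residue of $dx_1\wedge\dots\wedge dx_{n+2}/F$, on which $-1$ acts by $(-1)^{n+2-c}$. It is also generated by $\Omega$, on which $-1$ acts by $(-1)^{n-1}$. Hence $c$ is odd.
\end{proof}

\begin{prop}\label{prop:small-fixed}
Suppose that all stabilizers on $S\setminus\{o\}$ have order at most $2$, and that the fixed locus of $\mu_2$ on $S$ has dimension at most $1$. Then $x\in X$ is a hypersurface singularity.
\end{prop}

\begin{proof}
Embedding dimension is upper semicontinuous in the family $\cX\to\bA^1$. So it suffices to generate $B$ by $n+1$ elements.

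For a graded ring $A$ of dimension $d$, put $\deg A:=\lim_{\lambda\to1}(1-\lambda)^d\sum_j(\dim A_j)\lambda^j$. This degree depends only on the fundamental cycle. If $f\in A_j$ is a nonzerodivisor and $d\ge2$, then $\deg\divi(f)=j\deg A$. An invariant curve in $S$ with stabilizer $\mu_h$ has degree $1/h$. An invariant subvariety of dimension at least $2$ has trivial generic stabilizer, so it carries a homogeneous rational function of degree $1$. Taking the divisor of this function and using induction, we see that every positive-dimensional invariant subvariety of $S$ has degree in $\frac12\bZ$. The same then holds for equivariant finite covers of such subvarieties.

\smallskip
\textbf{Step 1.} \emph{If $\Spec A$ is such a cover, of dimension $d$ and degree $\frac12$, then $\dim A_1\le d-1$.}

This is clear for $d=1$. For $d\ge2$ we may assume that $A$ is normal and that $0\ne u\in A_1$. The divisor of $u$ has degree $\frac12$, so it is a prime divisor. Thus $A/(u)$ is a domain of degree $\frac12$, and we conclude by induction.

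\smallskip
\textbf{Step 2.} \emph{General elements $u_1,\dots,u_{n-1}\in B_1$ form a regular sequence.}

Suppose that $u_1,\dots,u_{n-d}$ is a regular sequence with reduced quotient $A$, where $d\ge2$. Then $A$ is Cohen--Macaulay of degree $1$, and $\dim A_1=d$. Either $\Spec A$ is irreducible, or it has two components of degree $\frac12$. In the second case $A_1$ does not inject into the ring of either component, by Step 1. Since $A$ is reduced, $A_1$ vanishes on neither component. So in both cases a general $u\in A_1$ is a nonzerodivisor.

To continue, we must show that $A/(u)$ is reduced when $d\ge3$. Suppose not. Being Cohen--Macaulay, it is not generically reduced, so its cycle is $2C$ with $\deg C=\frac12$. By Bertini's theorem, $C$ lies in the singular locus of $\Spec A$ or in the base locus of $A_1$. These loci contain only finitely many divisors and $u$ is general, so $C$ lies in the base locus. Thus a general element of $A_1$ has no zeros outside the base locus. This forces the restriction of $A_1$ to each component to have dimension at most $1$. Hence $d\le2$, a contradiction.

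\smallskip
\textbf{Step 3.} \emph{The ring $A:=B/(u_1,\dots,u_{n-1})$ is generated by two elements.}

It is Cohen--Macaulay, and $\dim A_j=1$ for all $j\ge0$. Let $u$ span $A_1$ and let $u'$ span $A_2$. If $u$ is not nilpotent, then $A=\bC[u]$. Otherwise the cycle of $A$ is twice a curve of degree $\frac12$, so $A_{\mathrm{red}}$ is a domain concentrated in even degrees. The nilradical is a torsion-free $A_{\mathrm{red}}$-module of rank one containing $u$, so it is concentrated in odd degrees. Hence $u'$ is a nonzerodivisor, and the elements $u'^j$ and $uu'^j$ span $A$.
\end{proof}

Finally we pass to the quotient. Let $\cX^\circ\subset\cX$ be the locus where some element of $\cR$ of positive degree does not vanish. Then
\[
\pi\colon W:=\Proj_X\bigoplus_{j\ge0}\fb_j=\cX^\circ/\bG_m\longrightarrow X
\]
is an isomorphism away from $x$. Define a $\bQ$-Cartier divisor $E$ by $\fb_a\cO_W=\cO_W(-aE)$ for sufficiently divisible $a$. It pulls back to $\divi(t)$ on $\cX^\circ$. By Proposition \ref{prop:fixed}(1), $\bG_m$ acts freely on $\cX^\circ$ in codimension $1$. So $E$ is reduced, and the valuations of its components are among the $v_i$. Therefore
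\begin{equation}\label{eq:KW}
K_W=\pi^*K_X+(n-1)E.
\end{equation}

Let $P\in\cX^\circ$ have stabilizer $\mu_h$ and image $z\in W$. Choose a homogeneous $g\in\cR$ of positive degree with $g(P)=1$. The action map $\{g=1\}\times\bG_m\to\cX$ is \'etale, and $z\in W$ is analytically the quasi-\'etale quotient of $P\in\{g=1\}$ by $\mu_h$. Thus $W$ is klt, and
\begin{equation}\label{eq:slice}
\theta(z,W)=\tfrac1h\,\theta(P,\{g=1\}).
\end{equation}

\section{Proofs}

In this section we prove Theorems \ref{thm:main} and \ref{thm:list}.

\subsection{Hypersurface singularities}

The following computation is standard.

\begin{prop}\label{prop:hyp}
Let $x\in X$ be a singular klt hypersurface singularity of dimension $n$, and let $r\ge0$ be the rank of the quadratic part of its equation $f$. If $r\ge4$, then $\theta(x,X)=p_{r-1}$. If $r\le3$, then $\theta(x,X)<p_3$.
\end{prop}

\begin{proof}
Give the coordinates weights $w_i>0$, and let $\delta$ be the weighted order of $f$. By \cite[Proposition 4.1]{Liu25},
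\begin{equation}\label{eq:weighted}
\hvol(x,X)\le\Bigl(\sum_iw_i-\delta\Bigr)^n\frac{\delta}{\prod_iw_i}.
\end{equation}
Write $f=x_1^2+\dots+x_r^2+g(x_{r+1},\dots,x_{n+1})$ with $\mult g\ge3$.

If $r\ge4$, give $x_1,\dots,x_r$ the weight $\frac{r-1}{r-2}$ and the other variables the weight $1$. Then \eqref{eq:weighted} reads $\theta(x,X)\le p_{r-1}$. Cutting by $x_{r+1},\dots,x_{n+1}$ leaves an ordinary double point of dimension $r-1$. So equality holds by Theorem \ref{thm:known}(5).

If $r\le3$, give $x_1,x_2,x_3$ the weight $\frac32$ and the other variables the weight $1$. Then $3\le\delta<\sum w_i$, and the right side of \eqref{eq:weighted} decreases with $\delta$ in this range. Hence $\theta(x,X)\le\frac89(1-\frac1{2n})^n<\frac89e^{-1/2}<p_3$.
\end{proof}

\subsection{Valuations at a point of $W$}

In this subsection and the next, we assume \eqref{eq:large} and keep the notation of Section \ref{sec:degen}.

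\begin{lem}[cf.\ \cite{OAI26b}]\label{lem:point}
For every closed point $z\in E$ we have $\theta(x,X)\le\frac12p_n+\theta(z,W)$.
\end{lem}

\begin{proof}
Let $w\in\Val_{W,z}$, scaled so that $A_X(w)=A_W(w)+(n-1)w(E)=1$. Let $j$ be sufficiently divisible, and put $i:=(n-1)j$. Dividing the elements of $\fb_i$ by a local equation of $iE$, we get
\[
\ell\bigl(\cO_{X,x}/\fa_j(w)\bigr)\le\ell(R/\fb_i)+\ell\bigl(\cO_{W,z}/\{f\mid w(f)\ge jA_W(w)\}\bigr).
\]
Letting $j\to\infty$ gives $\hvol(x,X)\le(n-1)^n+A_W(w)^n\vol_{W,z}(w)$. Now take the infimum over $w$.
\end{proof}

\subsection{Valuations moving along a subvariety}\label{sec:moving}

For $\tau>0$ put $s:=\frac{\tau}{1+\tau}$. For $b>0$ and an integer $k\ge1$, define
\begin{align*}
H(\tau,b)&:=\frac{e^{-s}}{s}(\tau b)^{1-s}=\Bigl(\frac b{1-s}\Bigr)^{1-s}\Bigl(\frac1{es}\Bigr)^s,\\
\kappa_k(\tau)&:=\int_0^\infty\frac{r^{k-1}}{(k-1)!}\Bigl(1-\frac r{(k+1)(1+\tau)}\Bigr)_+^{1+\tau}e^{-kr/(k+1)}\,dr,
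\end{align*}
where $(\cdot)_+$ denotes the positive part. The function $\kappa_k$ increases with $\tau$, and its limit is $1$.

Let $Z\subset E$ be an irreducible closed subvariety of dimension $l\ge1$, and put $d:=n-l$. Choose rational functions $m=(m_1,\dots,m_l)$ on $W$ that are regular at the generic point of $Z$ and restrict to a transcendence basis of $\bC(Z)$. For a very general $z\in Z$, the \emph{transversal slice} $z\in Y:=\{m=m(z)\}$ is a $d$-dimensional klt singularity. Up to an isomorphism of base fields, it is the geometric generic fiber of $m$ at a point over the generic point of $Z$. We identify the two.

\begin{prop}\label{prop:moving}
Let $v$ be a divisorial valuation centered at the point $z$ of the transversal slice $Y$. Put $\tau:=v(E|_Y)$ and $\rho:=e^{A_Y(v)-d}\vol(v)$. Then
\[
\theta(x,X)\le\tfrac12p_n+\rho,\qquad\text{and}\qquad\theta(x,X)\le H\bigl(\tau,\kappa_k(\tau)\rho\bigr)\quad\text{for }1\le k\le l.
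\]
\end{prop}

Note that the infimum of $\rho$ over all $v$ is $\theta(z,Y)$, the optimal scaling being $A_Y(v)=d$.

\begin{proof}
\textbf{Step 1.} \emph{A valuation of rank $n$.}

Regard $v$ as a valuation on the geometric generic fiber. There is a prime divisor $F$ with center $Z$, on a smooth birational model $W'\to W$, such that $v$ is $\lambda$ times the order along a component of the geometric generic fiber of $m|_F$, for some $\lambda>0$. At a general point of $F$, complete $m$ to \'etale coordinates $(y_1,\dots,y_d,m_1,\dots,m_l)$ on $W'$ with $F=\{y_1=0\}$. Let $U$ be the component of $\{y_1=\dots=y_d=0\}$ through this point.

Let $\xi$ be the minimizer of $x\in X$. Fix a countable algebraically closed subfield $k_0\subset\bC$ over which all these data are defined, as well as the ideals $\fb_j$ and $\fa_j(\xi)$ for $j\in\bN$. Choose $q\in U$ such that $m_1(q),\dots,m_l(q)$ are algebraically independent over $k_0$. We may take $z$ to be the image of $q$, and $v$ to be $\lambda$ times the order along $\{y_1=0\}$ on the fiber of $m$ through $q$.

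Expand functions at $q$ as power series in $y$ and $m-m(q)$. Order the exponents $(\beta,\mu)\in\bN^d\times\bN^l$ first by
\[
w(\beta,\mu):=\lambda\beta_1+|\mu|,\qquad|\mu|:=\textstyle\sum_i\mu_i,
\]
and then lexicographically. Let $\nu(f)$ be the smallest exponent occurring in $f$. The real valuation $w$ is monomial on $W'$ and centered at $z$. By adjunction and \eqref{eq:KW},
\begin{equation}\label{eq:Aw}
A_W(w)=A_Y(v)+l,\qquad A_X(w)=A_Y(v)+l+(n-1)\tau.
\end{equation}
So Section \ref{sec:convex} applies to $\nu$ on both $x\in X$ and $z\in W$. It also applies to leading exponents in $y$ on $z\in Y$. Let $\Sigma\subset\bR^n$ and $\Sigma_Y\subset\bR^d$ be the cones of $x\in X$ and $z\in Y$. We have $\int_{\Sigma_Y}e^{-w}=\vol(v)$.

\smallskip
\textbf{Step 2.} \emph{Differentiation.}

Let $D_i$ be a $k_0$-derivation of $\bC$ with $D_i(m_j(q))=-\delta_{ij}$. Extend it to $\bC(X)$ so that it kills all functions defined over $k_0$. It preserves the local rings $\cO_{X,x}$, $\cO_{W,z}$, $\cO_{W',q}$ and the ideals $\fb_j$, $\fa_j(\xi)$. On power series it acts as $\partial/\partial m_i$ plus the action of $D_i$ on the coefficients. The second term creates no new exponents. Therefore
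\begin{equation}\label{eq:diff}
\nu(f)=(\beta,\mu)\text{ with }\mu_i>0\quad\Longrightarrow\quad\nu(D_if)=(\beta,\mu-\mathbf e_i).
\end{equation}
Thus $\Sigma$ and $\Delta(\fa_\bullet(\xi))$ are stable under decreasing the coordinates $\mu_i$ toward $0$. So the function $G$ in \eqref{eq:moments} is nonincreasing in each $\mu_i$.

Likewise, if $(\beta,\mu)$ is a value of $\nu$ on $\cO_{W,z}$, then so is $(\beta,0)$. A function with value $(\beta,0)$ restricts to a function on $Y$ with leading exponent $\beta$. Hence
\begin{equation}\label{eq:product}
\nu(\cO_{W,z}\setminus0)\subset\Sigma_Y\times\bR_{\ge0}^l.
\end{equation}
This gives $\vol_{W,z}(w)\le\vol(v)$. Since $(A_W(w)/n)^n\le e^{A_W(w)-n}$, we obtain $\theta(z,W)\le\rho$. The first inequality now follows from Lemma \ref{lem:point}.

\smallskip
\textbf{Step 3.} \emph{The constraint from $\fb_\bullet$.}

We regroup the coordinates. From now on $\mu\in\bR^k$ denotes the last $k$ coordinates, and $\beta\in\bR^{n-k}$ denotes the others. Thus $w=w(\beta)+|\mu|$. Put $\Lambda:=\Sigma_Y\times\bR_{\ge0}^{l-k}$, so that $\Sigma\subset\Lambda\times\bR_{\ge0}^k$.

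A local equation of $aE$ defined over $k_0$ is killed by every $D_i$. By \eqref{eq:diff}, its value is $(a\bfu,0)$ for some $\bfu\in\Lambda$, and $w(\bfu)=\tau$. For $\beta\in\Lambda$ let $\iota(\beta):=\max\{i\ge0\mid\beta-i\bfu\in\Lambda\}$, and write $\beta=\alpha+\iota\bfu$. This identifies $\Lambda$ with $\{\iota=0\}\times\bR_{\ge0}$, and Lebesgue measure with a product $d\alpha\,d\iota$. Since $\int_\Lambda e^{-w}=\vol(v)$, we have
\begin{equation}\label{eq:alpha}
\int e^{-w(\alpha)}d\alpha=\tau\vol(v).
\end{equation}
Elements of $\fb_{aj}$ are divisible in $\cO_{W,z}$ by the equation of $ajE$. So \eqref{eq:product} gives $\Delta(\fb_\bullet)\subset\{\iota\ge1\}$. By \eqref{eq:covol},
\begin{equation}\label{eq:iota}
\int_\Sigma e^{-\iota}\le\mult(\fb_\bullet)=1.
\end{equation}

\smallskip
\textbf{Step 4.} \emph{The estimate.}

Write $\theta:=\theta(x,X)$. Fix $\beta$ and the direction of $\mu$, and put $r:=|\mu|$. The corresponding part of $\Sigma$ is a segment $0\le r\le N$, and Lebesgue measure disintegrates along it as $r^{k-1}dr$. We view $N$ as a function on $\Sigma$ that is constant on these segments. It is finite almost everywhere by \eqref{eq:iota}. The mean of $r$ on a segment is $\frac k{k+1}N$. Put
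\[
\bar w:=w(\beta)+\tfrac k{k+1}N.
\]
By Step 2, $e^{-G}$ is nondecreasing along each segment. Chebyshev's integral inequality and \eqref{eq:moments} give
\[
\int_\Sigma\bar we^{-G}\le\int_\Sigma we^{-G}\le A_X(w)\theta.
\]
Jensen's inequality for the probability measure $\theta^{-1}e^{-G}$ then yields
\begin{equation}\label{eq:lower}
I:=\int_\Sigma e^{-(1-s)\bar w}\ge\theta\,e^{\,n-(1-s)A_X(w)}.
\end{equation}

To bound $I$ from above, put
\[
\varphi(r):=\Bigl(1-\frac{(1-s)r}{k+1}\Bigr)e^{-(1-s)kr/(k+1)}.
\]
Then $\int_0^N\varphi(r)r^{k-1}dr=e^{-(1-s)kN/(k+1)}\int_0^Nr^{k-1}dr$ for every $N$. Also $(1-s)w(\beta)=s\iota+(1-s)w(\alpha)$. Hence
\[
I=\int_\Sigma e^{-s\iota-(1-s)w(\alpha)}\varphi(|\mu|)\le\int_\Sigma e^{-s\iota}\psi^{1-s},\qquad\text{where }\psi(\alpha,\mu):=e^{-w(\alpha)}\varphi(|\mu|)_+^{1+\tau}.
\]
For every measurable $J\subset\bR$ we have $\int_Je^{-s\iota}d\iota\le\frac1s(\int_Je^{-\iota}d\iota)^s$, as one sees by taking $e^{-\iota}$ as the variable. Apply this for fixed $(\alpha,\mu)$, and then apply H\"older's inequality. By \eqref{eq:alpha} and \eqref{eq:iota},
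\begin{equation}\label{eq:upper}
I\le\frac1s\Bigl(\int_\Sigma e^{-\iota}\Bigr)^s\Bigl(\int\psi\,d\alpha\,d\mu\Bigr)^{1-s}\le\frac1s\bigl(\tau\vol(v)\kappa_k(\tau)\bigr)^{1-s}.
\end{equation}
Finally, \eqref{eq:Aw} gives $(1-s)A_X(w)-n=(1-s)(A_Y(v)-d)-s$. Combining \eqref{eq:lower} and \eqref{eq:upper}, we obtain $\theta\le H(\tau,\kappa_k(\tau)\rho)$.
\end{proof}

\begin{lem}\label{lem:numbers}
\begin{enumerate}
\item For every $\tau>0$ we have $H(\tau,\kappa_1(\tau)/3)<0.666$.
\item For every odd integer $\tau>0$ we have $H(\tau,\kappa_2(\tau)/e)<0.666$.
\end{enumerate}
\end{lem}

\begin{proof}
The weighted AM--GM inequality gives $H(\tau,b)\le b+1/e$. Also $\partial_s\log H=-\log(e\tau b)$, so $H(\tau,b)$ decreases in $\tau$ once $e\tau b\ge1$.

(1) With $u=1+\tau$ we have
\[
\kappa_1(\tau)=2u\int_0^1(1-y)^ue^{-uy}dy=2ue^{-u}\sum_{j\ge0}\frac{u^j}{j!\,(u+j+1)}.
\]
This gives $\kappa_1(\frac32)<0.893$, $\kappa_1(\frac74)<0.903$ and $\kappa_1(\frac52)<0.925$. As $\kappa_1$ is increasing and at most $1$, we get the following bounds.
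\[
\begin{array}{c|c}
\text{range of }\tau&\text{upper bound for }H(\tau,\kappa_1(\tau)/3)\\ \hline
\tau\le3/2&0.893/3+1/e<0.6656\\
3/2\le\tau\le7/4&H(3/2,\,0.903/3)<0.6656\\
7/4\le\tau\le5/2&H(7/4,\,0.925/3)<0.6646\\
5/2\le\tau&H(5/2,\,1/3)<0.6507
\end{array}
\]

(2) We compute $\kappa_2(1)=\frac9{32}(3-7e^{-4})<0.808$. So for $\tau=1$ the value is $\frac2e\sqrt{\kappa_2(1)}<0.662$. For $\tau\ge3$ it is at most $H(3,1/e)=\frac4{3e}3^{1/4}<0.646$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M_n\le1$ be the supremum of the densities of $n$-dimensional klt non-hypersurface singularities. By Theorem \ref{thm:known}(1),(2), we have $M_2,M_3\le\frac12=p_2$. We prove by induction that
\begin{equation}\label{eq:goal}
M_n<\min\{\tfrac23,\,p_{n-1}\}\qquad\text{for }n\ge4.
\end{equation}
By the induction hypothesis and Proposition \ref{prop:hyp}, a singular klt point of dimension $d<n$ has density at most $p_d$. In dimension $n$, a singular klt point has density at most $\max\{M_n,p_n\}$.

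Let $x\in X$ be an $n$-dimensional klt non-hypersurface singularity satisfying \eqref{eq:large}. By Proposition \ref{prop:small-fixed}, one of the following two cases occurs.

\smallskip
\textbf{Case 1.} \emph{Some $P\in S\setminus\{o\}$ has a stabilizer of order at least $3$.}

The slice in \eqref{eq:slice} has dimension $n$, and it is singular by Proposition \ref{prop:fixed}(1). Lemma \ref{lem:point} gives
\[
\theta(x,X)\le\tfrac12p_n+\tfrac13\max\{M_n,p_n\}.
\]

\smallskip
\textbf{Case 2.} \emph{All stabilizers on $S\setminus\{o\}$ have order at most $2$, and the fixed locus of $\mu_2$ on $S\setminus\{o\}$ has a component $C$ of dimension $c\ge2$.}

We apply Section \ref{sec:moving} to $Z:=C/\bG_m\subset E$. Here $l=c-1$ and $d=n+1-c\le n-1$. Choose a homogeneous $g\in\cR$ of positive degree that does not vanish identically on $C$. The map $(g,m)\colon\cX\dashrightarrow\bA^c$ is $\mu_2$-invariant, and it is generically \'etale on $C$. Let $P\in C\cap\{g=1\}$ lie over a very general $z\in Z$, and let $\tY$ be the fiber of $(g,m)$ through $P$.

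Then $P\in\tY$ is a klt singularity of dimension $d$, cut out in $\cX$ by $c$ equations. It is singular because $P\in\cX$ is, so $d\ge2$. The point $P$ is an isolated fixed point of $\mu_2$ on $\tY$, and the quotient is analytically the transversal slice $z\in Y$. Hence
\[
\theta(z,Y)=\tfrac12\theta(P,\tY).
\]
If $P\in\tY$ is a hypersurface singularity, then so is $P\in\cX$. In that case Proposition \ref{prop:fixed}(2) shows that
\begin{equation}\label{eq:odd}
c\ge3,\qquad\text{and }\mu_2\text{ acts by }-1\text{ on }T_P\tY.
\end{equation}

So either $c=2$ and $P\in\tY$ is a non-hypersurface singularity of dimension $n-1$, or $d\le n-2$. Either way $\theta(P,\tY)\le p_{n-2}$ by induction. The first inequality of Proposition \ref{prop:moving} gives
\[
\theta(x,X)\le\tfrac12(p_n+p_{n-2}).
\]

We claim that also $\theta(x,X)\le0.666$. Suppose first that $\theta(P,\tY)\le\frac23$. For every $\epsilon>0$ we can choose $v$ with $\rho\le(1+\epsilon)/3$. Proposition \ref{prop:moving} with $k=1$ and Lemma \ref{lem:numbers}(1) give $\theta(x,X)\le0.666(1+\epsilon)$, and the claim follows.

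Suppose now that $\theta(P,\tY)>\frac23$. By induction and Proposition \ref{prop:hyp}, $P\in\tY$ is a double point of rank at least $7$. So $\ord_P$ is a divisorial valuation on $\tY$ with log discrepancy $d-1$ and volume $2$. The valuation $v$ that it induces on $Y$ has log discrepancy $d-1$ and volume $1$. Thus $\rho=1/e$. The function $t$ is anti-invariant under $\mu_2$, so $\tau=\ord_P(t|_{\tY})$ is odd by \eqref{eq:odd}. Also $l\ge2$ by \eqref{eq:odd}. The claim now follows from Proposition \ref{prop:moving} with $k=2$ and Lemma \ref{lem:numbers}(2).

\smallskip
Including the singularities that do not satisfy \eqref{eq:large}, we have shown that
\[
M_n\le\max\Bigl\{\bigl(1-\tfrac1{2n}\bigr)^n,\ \ \tfrac12p_n+\tfrac13\max\{M_n,p_n\},\ \ \min\bigl\{\tfrac12(p_n+p_{n-2}),\,0.666\bigr\}\Bigr\}.
\]
The first term is less than $0.587$ for $n=4$, and it is always less than $e^{-1/2}<p_4$. The third term is less than $0.567$, $0.625$, $0.652$ for $n=4,5,6$ respectively, and it is always less than $\frac23<p_6$. So both are less than $\min\{\frac23,p_{n-1}\}$.

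If $M_n>p_n$, we would therefore have $M_n\le\frac12p_n+\frac13M_n$, which is absurd. So the second term equals $\frac56p_n$. This is less than $0.528$ for $n=4$, and it is always less than $\frac5{3e}<p_4$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:list}]
Combine Theorem \ref{thm:main} and Proposition \ref{prop:hyp}. For (1), use $p_5<\frac23<p_6$. For (2), note that the double points of rank $n$ are exactly the $A_k$-singularities with $2\le k\le\infty$.
\end{proof}

\section{Applications and examples}

We now prove Theorems \ref{thm:SE} and \ref{thm:Fano}, and then discuss how far the threshold $\frac23$ could be lowered.

\begin{proof}[Proof of Theorem \ref{thm:SE}]
The metric cone over $L$ is an affine variety $X$ that is klt and smooth away from its vertex $x$. Its Reeb vector field defines a grading of $\cO(X)$. The associated valuation is the minimizer $\xi$, and $\theta(x,X)=\vol(L)/\vol(\mathbb S^{2n-1})$; see \cite{MSY08,CS18,LX18}. By Theorem \ref{thm:list}, $x\in X$ is smooth or a double point of rank $r\ge7$.

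In the first case $\xi=\ord_x$ by uniqueness, so $X=\bA^n$ with the standard Reeb field. In the second case, consider the weights in the proof of Proposition \ref{prop:hyp}. The initial form of the equation is $x_1^2+\dots+x_r^2$. So these weights define a valuation with log discrepancy $n$ and volume $p_{r-1}$, which must be $\xi$. Since $\cO(X)$ is the graded ring of $\xi$, we get $X\cong\{x_1^2+\dots+x_r^2=0\}\subset\bA^{n+1}$, with these weights. The singularity is isolated, so $r=n+1$.

Thus $X$ is $\bA^n$ or the quadric cone, with its standard Reeb field. The result follows from the uniqueness of Sasaki--Einstein metrics \cite{NS12}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Fano}]
By \cite{Liu18}, we have $(-K_V)^n\le(n+1)^n\theta(x,V)$ for every closed point $x\in V$. Now apply Theorem \ref{thm:list}(1). Near a double point of rank $r$, the singular locus has codimension at least $r-1$.
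\end{proof}

\begin{expl}
Let $X=\{x_0x_1=Q(x_2,\dots,x_n)\}$ be the ordinary double point of dimension $n\ge4$, and let $T$ be the $x_0$-axis. Then $\fb_\bullet$ is the filtration in which $x_1$ has weight $2$ and the other variables have weight $1$. We get
\[
\cX=\{t\,x_0x_1=Q\},\qquad S=\{Q=0\}\subset\bA^{n+1}.
\]
The fixed locus of $\mu_2$ is the $x_1$-axis, and the slice along it is again an ordinary double point. So Lemma \ref{lem:point} is an equality here.
\end{expl}

\begin{expl}\label{expl:sharp}
\begin{enumerate}
\item The quotient singularity $\frac12(1,\dots,1)$ has density $\frac12$, and it is not a hypersurface singularity for $n\ge3$.
\item A smooth Fano intersection of two quadrics is K\"ahler--Einstein \cite{AGP06}. So the $n$-dimensional cone over it has density $4(1-\frac2n)^n$ by \cite{LL19}. These densities tend to $4/e^2$.
\item Theorem \ref{thm:list}(2) fails for $n=3$. The threefold $A_2$-singularity has density $\frac{125}{243}>p_2$; see \cite[Example 5.2]{Liu25}.
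\end{enumerate}
\end{expl}

These examples suggest the optimal form of Theorem \ref{thm:main}, which our estimates do not reach.

\begin{que}\label{que:sharp}
Does every klt non-hypersurface singularity of dimension $n\ge3$ satisfy
\[
\theta(x,X)\le\max\bigl\{\tfrac12,\ 4\bigl(1-\tfrac2n\bigr)^n\bigr\}\,?
\]
Is every klt singularity of density greater than $\frac12$ a local complete intersection?
\end{que}

\end{document}
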